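\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}

\begin{document}

\title{Stationary States and the Absorbing Transition of the Facilitated
Exclusion Process on the Kagome, Pyrochlore and Related Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Keywords:} Facilitated exclusion process, conserved lattice gas,
absorbing-state transition, translation invariant stationary states,
hyperuniformity, dimers

\begin{abstract}
We find the critical density and all translation invariant stationary states of
the facilitated exclusion process on a family of lattices which exists in every
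dimension and includes the kagome, checkerboard and pyrochlore lattices. A
particle jumps to an empty neighboring site when the jump takes it away from an
occupied neighbor. If the elementary cells of the lattice have $z$ sites, the
critical density is exactly $1/z$. Every ergodic initial state of lower density
freezes. At each higher density there is one extremal stationary state, an
explicit Gibbs state, and the process started from a Bernoulli measure converges
to it. The stationary states at the critical density are dimer states and are
hyperuniform. Those approached from above have maximal entropy; on the kagome
lattice the limit is the uniform lozenge tiling. At the transition the activity
vanishes linearly and the compressibility at least linearly. On a torus, the
transient has polynomial mean duration for every initial configuration.
\end{abstract}

\section{Introduction}

In the {\it facilitated exclusion process} (FEP), or conserved lattice gas
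\cite{RPV}, a particle can move only with the help of a neighboring particle. On
$\Z$ the model is well understood. Its critical density is $1/2$, and its
stationary states are known both in continuous time \cite{AGLS,BESS} and, up to a
uniqueness conjecture made there, for the synchronous dynamics studied by
Goldstein, Lebowitz and Speer \cite{GLS1}. In higher dimensions, simulations
\cite{RPV,HL,GLS2,ERSS} indicate a sharp transition from freezing to permanent
activity, a hyperuniform critical state, and a compressibility which tends to
zero as the critical density is approached from above. Here we prove these
statements on a family of lattices in arbitrary dimension.

We use the following rule: {\it a particle at $e$ jumps at rate one to each empty
neighbor $f$, provided that $e$ has an occupied neighbor which is not adjacent to
$f$}. On a graph without triangles, such as $\Z^d$, any occupied neighbor will
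do, and this is the usual continuous-time model.

To define the lattices, let $S\subset\Z^d$ be a set of $z\ge2$ points whose
differences generate $\Z^d$. Let $G$ be the bipartite graph with {\it even}
vertices $x\in\Z^d$, {\it odd} vertices $y'$, $y\in\Z^d$, and an edge from $x$ to
$(x+s)'$ for each $s\in S$. The {\it sites} of our lattice are the edges of $G$.
We call the vertices of $G$ {\it cells}, so that a cell contains $z$ sites and a
site lies in two cells. Two sites are neighbors if they share a cell. The main
examples are:
\begin{center}
\begin{tabular}{llll}
$S$&$G$&lattice&$1/z$\\\hline
$\{0,1\}$&$\Z$&$\Z$&$1/2$\\
$\{00,10,01\}$&hexagonal&kagome&$1/3$\\
$\{0,1\}^2$&square&checkerboard&$1/4$\\
$\{000,100,010,001\}$&diamond&pyrochlore&$1/4$
\end{tabular}
\end{center}
The hypercubic lattices with $d\ge2$ are not of this form, and we prove nothing
about them.

A {\it state} is a probability measure on configurations. As in \cite{GLS1}, TI
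means invariant under the translations of $\Z^d$, TIS means TI and stationary, and
ETIS means extremal among TIS states. The density $\rho$ of a TI state is the mean
number of particles per site. Three sets of configurations organize the results.
Let $F$ consist of those with at most one particle in each cell; they are frozen.
Let $\C$ consist of the {\it covers}, which have at least one particle in each
cell. Then $\D=F\cap\C$ is the set of dimer coverings of $G$. Put $\rho_c=1/z$.

For $\rho<\rho_c$ the ETIS states are the ergodic states on $F$. From any ergodic
initial state of such a density, almost surely every site changes only finitely
many times (Theorem~\ref{low}).

For $\rho=\rho_c$ the ETIS states are the ergodic states on $\D$. From any ergodic
initial state of this density the activity tends to zero, and every limit state is
carried by $\D$ (Theorem~\ref{crit}). In such a state the number of particles in a
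union of even cells does not fluctuate at all.

For each $\rho_c<\rho<1$ there is exactly one ETIS state $\nu_\rho$, the Gibbs
state whose only interaction is the requirement that the configuration be a cover
(Theorem~\ref{high}). The process started from the Bernoulli measure of density
$\rho$ converges to $\nu_\rho$ (Theorem~\ref{conv}). Under $\nu_\rho$ the density
of particles with an occupied neighbor is of order $\rho-\rho_c$, and the variance
of the number of particles in a cube of side $L$ is $O((\rho-\rho_c)L^d)$,
uniformly in $L$. As $\rho\searrow\rho_c$ the limit states are dimer states of
maximal entropy (Theorem~\ref{near}). Thus for $z\ge3$ the critical state reached
from above is hyperuniform but, in contrast with the case of $\Z$, disordered.

\begin{remark}
We know of no earlier determination of the critical density of this process on a
lattice of dimension greater than one. Kim, Lee and Seo \cite{KLS} study
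recurrent classes and transients on the hypercubic torus, where they describe a
dynamical transition as expected. Guha Ray, Banerjee and Mohanty \cite{GBM} obtain
an explicit steady state for a more restrictive rule on the square lattice.

Several of our tools are borrowed. Moving a defect along an alternating path, and
counting such paths, come from \cite{JS,KRS}; Lemma~\ref{growth} is an amenable
analogue of the expansion argument of \cite{LN}. The recursion of
Appendix~\ref{rec} is that of \cite{LLL,LLZ}. The use of entropy production follows
\cite{H,GPV}, and the passage from canonical to grand canonical Gibbs states
follows \cite{G}. The main new step in Theorem~\ref{conv} is a transport estimate
with diffusive scaling for the constrained dynamics. It lets us bound the entropy
lost in irreversible jumps by a small multiple of the entropy produced.
\end{remark}

\section{Preliminary considerations}

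We write $vw$ for the site common to the cells $v$ and $w$, and $\eta\pm e$ for
$\eta$ with a particle added or removed at $e$. Let $n_v$ be the number of
particles in $v$. The cell is {\it vacant} if $n_v=0$ and {\it crowded} if
$n_v\ge2$. A particle is {\it free} if both of its cells are crowded. The
automorphism $x\mapsto(-x)'$, $y'\mapsto-y$ exchanges even and odd cells.
Constants $c,C>0$ depend only on $S$ unless we say otherwise.

The jump rule now reads as follows: a {\it move} takes a particle from $vw$ to an
empty site $wu$, and is allowed exactly when $v$ is crowded. It lowers $n_v$,
raises $n_u$, and leaves $n_w$ unchanged. Two consequences are basic.
\begin{itemize}
\item No cell ever becomes vacant.
\item Call the move {\it filling} if $u$ was vacant. The reverse of a non-filling
move is again an allowed non-filling move.
\end{itemize}
Also, in any TI state $\mu$ of density $\rho$, and for any cell $v$,
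\begin{equation}\label{balance}
\mu\bigl((n_v-1)_+\bigr)-\mu(n_v=0)=z\rho-1 .
\end{equation}

We construct the process from independent Poisson clocks and use the standard
consequences. The whole history is ergodic under translations if the initial state
is. Influence travels at finite speed, up to exponentially small probabilities. A
finite sequence of moves permitted by a local pattern has positive probability of
being carried out in unit time; so if the pattern is present at arbitrarily large
times, the sequence is almost surely carried out at arbitrarily large times.

We need three combinatorial lemmas.

\begin{lemma}\label{relay}
Let $v_0,\dots,v_k$ be a self-avoiding path in $G$ and let $e_i=v_{i-1}v_i$.
Suppose that $e_1$ and $e_k$ are empty in $\zeta$ and that none of
$v_0,\dots,v_{k-1}$ is vacant in $\zeta$. Then $\zeta+e_1$ can be taken to
$\zeta+e_k$ by making each move $e_i\to e_{i+1}$ once. In particular, if there are
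both a free particle and a vacant cell, then some vacant cell can be filled; and in
a cover a free particle can be carried to any empty site, with no other change.
\end{lemma}

\begin{proof}
Let $i<j$ be consecutive indices of sites empty in $\zeta$. Starting from
$\zeta+e_i$, make the moves $e_l\to e_{l+1}$ for $l=j-1,\dots,i$. For $l>i$ the
cell $v_{l-1}$ is crowded because of $e_{l-1}$. For $l=i$ it is crowded because it
is not vacant in $\zeta$. The result is $\zeta+e_j$, and we repeat. For the last
statements use a shortest path to the nearest vacant cell, or to the given site.
\end{proof}

Fix a dimer covering $M$; except in Appendix~\ref{torus} we take the one formed by
the edges from $x$ to $(x+s_0)'$, for some $s_0\in S$. Order the sites of each even
cell, with the site of $M$ first. A particle is {\it surplus} if it is not the first
particle of its even cell. A surplus particle $e_0=v_0w_0$ starts a {\it chain}
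$e_i=v_iw_i$ as follows. If $w_i$ is crowded, stop. Otherwise let $v_{i+1}$ be the
partner of $w_i$ in $M$. If $v_{i+1}$ is vacant, stop; otherwise let $e_{i+1}$ be
its first particle.

\begin{lemma}\label{chain}
No site occurs twice in one chain or in two different chains. The moves
$e_i\to w_iv_{i+1}$ are allowed, in order, and for a finite chain they end by
filling a vacant cell or by making its last particle free. In a TI state in which
even cells are crowded with positive probability, finite chains occur with
positive probability.
\end{lemma}

\begin{proof}
The site $e_{i+1}$ determines $w_i$, whose only particle is $e_i$, and a surplus
particle has no predecessor. This gives the first statement. The site $e_0$ is not
in $M$. If $e_i\notin M$ and $w_i$ is not crowded, then $w_iv_{i+1}\in M$ is empty,
so $e_{i+1}\notin M$. Hence each move has an empty target, and it crowds
$v_{i+1}$ unless that cell is vacant. This gives the second statement. Finally, by
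disjointness the chains with more than $k$ particles have density at most $z/k$ per
even cell.
\end{proof}

Say that $A\subset\Z^d$ has {\it uniform density} $a$ if
$r^{-d}|A\cap rQ|\to a\,{\rm vol}(Q)$ as $r\to\infty$, for every box
$Q\subset\mathbb R^d$. An ergodic random set almost surely has a uniform density.

\begin{lemma}\label{growth}
Suppose that $\eta$ has a crowded even cell $v_0$ and that its vacant even cells
have uniform density $a>0$. Then some finite sequence of moves fills a vacant cell.
\end{lemma}

\begin{proof}
Suppose not. Let $R_0=\{v_0\}$, let $W_r$ be the set of odd cells joined to $R_r$
by an occupied site, and let $R_{r+1}$ be the set of neighbors of $W_r$ in $G$. We
claim that no cell of any $R_r$ is vacant and no cell of any $W_r$ is crowded. At
the first failure take a shortest sequence $v_0,w_0,v_1,\dots$ leading to the
offending cell, with each $v_iw_i$ occupied and $w_i$ adjacent to $v_{i+1}$. Its
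cells are distinct, and each $w_i$ before the end contains one particle. So the
moves $v_iw_i\to w_iv_{i+1}$ are allowed in order. They either fill a vacant cell
or produce a free particle, and Lemma~\ref{relay} gives a contradiction.

It follows that $|R_r|\le|W_r|$. Identifying cells with points of $\Z^d$, we have
$R_{r+1}=W_r-S$, so that for $s,s'\in S$,
\[
|(W_r-s)\,\triangle\,(W_r-s')|\le2(|R_{r+1}|-|W_r|)\le2(|W_{r+1}|-|W_r|).
\]
Since $S-S$ generates $\Z^d$, the number $b_r$ of bonds of $\Z^d$ leaving $W_r$ is
at most $C(|W_{r+1}|-|W_r|)$. The isoperimetric inequality then gives
$|W_r|\ge cr^d$. But $W_r$ lies within distance $Cr$ of $v_0$, so
$b_r\le Cr^{d-1}$ for infinitely many $r$.

Cover this region by boxes of side $\epsilon r$. The set $W_r-s$ contains no vacant
cell, so for large $r$ it misses a fraction at least $a/2$ of each box. The
Poincar\'e inequality in each box yields $|W_r|\le C\epsilon rb_r/a$. For small
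$\epsilon$ this is a contradiction.
\end{proof}

\begin{lemma}\label{dich}
Every TIS state is carried by $F\cup\C$, and every ETIS state by $F$ or by
$\C\setminus F$.
\end{lemma}

\begin{proof}
In a TIS state the probability that a given cell is vacant is constant in time, so
filling moves never occur. Hence, almost surely, no finite sequence of moves fills
a vacant cell. Consider an ergodic component with crowded cells, which by symmetry
we may take to be even. By Lemma~\ref{chain} a free particle can almost surely be
produced, so by Lemma~\ref{relay} there is no vacant cell. The second statement
follows because the restriction of a stationary state to $F$ is stationary.
\end{proof}

\section{Low density}

Let $\eta_t$ denote the process and $\mu_t$ its law.

\begin{lemma}\label{survive}
Let $\mu_0$ be ergodic. If an even cell has positive probability of staying vacant
forever, then almost surely each even cell is crowded only during a bounded set of
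times. The same holds for odd cells.
\end{lemma}

\begin{proof}
Let $U$ be the set of cells which stay vacant forever. Almost surely its even part
has positive uniform density. Suppose that $v_0$ is crowded at times
$t_j\to\infty$, and let $\xi$ be a limit point of $\eta_{t_j}$. In $\xi$ the cell
$v_0$ is crowded, and the set of vacant cells is exactly $U$. By
Lemma~\ref{growth}, a finite sequence of moves from $\xi$ fills a cell of $U$. The
local pattern which permits this sequence is present at arbitrarily large times.
There are countably many local patterns, so almost surely that cell is filled,
contrary to the definition of $U$.
\end{proof}

\begin{theorem}\label{low}
(a) The ETIS states of density $\rho<\rho_c$ are the ergodic states on $F$ of that
density. (b) If $\mu_0$ is ergodic with density $\rho<\rho_c$, then almost surely
every site changes only finitely many times, and $\lim_t\eta_t\in F$.
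\end{theorem}

\begin{proof}
A TI state on $\C$ has density at least $\rho_c$, and every state on $F$ is
stationary. So (a) follows from Lemma~\ref{dich}. By \eqref{balance}, each cell is
vacant at time $t$ with probability at least $1-z\rho$. Since the vacant set only
shrinks, it stays vacant forever with at least this probability. Thus
Lemma~\ref{survive} applies to both parities, and (b) follows because every move
requires a crowded cell nearby.
\end{proof}

\section{Density $\rho=1/z$}

\begin{theorem}\label{crit}
(a) The ETIS states of density $\rho_c$ are the ergodic states on $\D$. (b) If
$\mu_0$ is ergodic with density $\rho\ge\rho_c$, then almost surely no cell stays
vacant forever. (c) If moreover $\rho=\rho_c$, then every limit point of $\mu_t$ is
carried by $\D$.
\end{theorem}

\begin{proof}
By \eqref{balance}, a TI state of density $\rho_c$ on $F$ or on $\C$ is carried by
$\D$. With Lemma~\ref{dich} this gives (a). If a cell $v$ stayed vacant with
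probability $a>0$, then Lemma~\ref{survive} would give $\mu_t((n_v-1)_+)\to0$, and
\eqref{balance} would give $z\rho-1=-a<0$. This proves (b), and (c) follows from
(b) and \eqref{balance}.
\end{proof}

Let $V(L)$ be the variance of the number of particles in the even cells of
$\{1,\dots,L\}^d$. Every state on $\D$ is hyperuniform in the strongest sense:
$V(L)=0$. For $\rho>\rho_c$, on the other hand, \eqref{balance} shows that crowded
cells keep a positive density at all times.

\begin{remark}
So far we have used only that the rates of the allowed moves are local, TI and
positive. Theorems~\ref{low} and~\ref{crit} therefore hold for all such rates,
including asymmetric ones.
\end{remark}

\section{High density}

\subsection{Gibbs states on covers}

A {\it Gibbs state with fugacity $\lambda>0$} is a state on $\C$ such that, for
every finite set $\Lambda$ of sites, the conditional law in $\Lambda$ given the
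outside assigns to each cover a weight $\lambda^{N}$, where $N$ is its number of
particles in $\Lambda$. Adding a particle to a cover gives a cover, in which the
new particle is free, and repeated additions lead to the full configuration on
$\Lambda$. So a state $\mu$ on $\C$ is Gibbs if and only if
\begin{equation}\label{gnz}
\mu\bigl(g(\eta-e);\,e\text{ free}\bigr)=\lambda\,\mu\bigl(g(\eta);\,e\text{ empty}\bigr)
\end{equation}
for all sites $e$ and local functions $g$. Let $s(\mu)$ denote the entropy per even
cell of a TI state.

\begin{lemma}\label{gibbs}
For each $\lambda>0$ there is exactly one Gibbs state. It is TI and mixing, and is
the unique TI state on $\C$ which maximizes $s(\mu)+z\rho(\mu)\log\lambda$. Its
density is a continuous, strictly increasing function of $\lambda$, with range
$(\rho_c,1)$.
\end{lemma}

\begin{proof}
Uniqueness and mixing follow from Lemma~\ref{est}(a). Maximizers exist by upper
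semicontinuity of $s$, and are Gibbs by the Lanford--Ruelle theorem
\cite[Chapter~4]{R}. So the maximizer is unique. Different fugacities give
different states, and hence the density is strictly increasing.

By Lemma~\ref{est}(b), applied with $A$ the set of all even cells in a finite
volume, $\log(z\rho-1)$ is a Lipschitz function of $\log\lambda$. Clearly
$\rho\ge\lambda/(1+\lambda)$. Finally, comparison with any TI state $\mu$ on $\D$
shows that the Gibbs state $\nu$ satisfies
\begin{equation}\label{var}
s(\nu)\ge s(\mu)+(z\rho-1)\log(1/\lambda),
\end{equation}
so that $\rho\to\rho_c$ as $\lambda\to0$.
\end{proof}

We write $\nu_\rho$ for the Gibbs state of density $\rho$ and $\lambda_\rho$ for
its fugacity. Let $\rho_a$ be the density of particles with an occupied neighbor.

\begin{theorem}\label{near}
For $\rho_c<\rho<1$ there is $c(\rho)>0$ such that under $\nu_\rho$, for all $L$,
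\[
\rho-\rho_c\le\rho_a\le4(\rho-\rho_c),\qquad
c(\rho)L^d\le V(L)\le2z^2(\rho-\rho_c)L^d .
\]
Every limit point of $\nu_\rho$ as $\rho\searrow\rho_c$ has maximal entropy among
the TI states on $\D$.
\end{theorem}

\begin{proof}
On $\C$ we have $n_v-1\le n_v{\bf1}\{n_v\ge2\}\le2(n_v-1)$. With \eqref{balance}
this gives the bounds on $\rho_a$. Let $N_A=\sum_{v\in A}n_v$ for a finite set $A$
of even cells. By Lemma~\ref{est}(b),
\[
{\rm Var}\,N_A=\sum_{v\in A}{\rm Cov}(n_v-1,N_A)\le2z(z\rho-1)|A|.
\]
For the lower bound, condition on all sites outside $M$. The sites of $M$ are then
independent, and each has positive conditional variance with positive probability.
The last statement follows from \eqref{var} and upper semicontinuity.
\end{proof}

For $z\ge3$ the maximal entropy on $\D$ is positive: by Schrijver's bound \cite{S}
it is at least $(z-1)\log(z-1)-(z-2)\log z$. For the hexagonal and square graphs
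the state of maximal entropy is unique \cite{BP,Sh,KOS}. So on the kagome and
checkerboard lattices, $\nu_\rho$ converges to the uniform lozenge and domino
tiling measures, whose correlations are determinantal \cite{K}.

\subsection{ETIS states}

We shall use the process on the torus obtained by identifying cells modulo
$L\Z^d$. For a TI law $p$ on the torus put
\begin{gather*}
h=-L^{-d}\sum_\eta p(\eta)\log p(\eta),\qquad
r=L^{-d}\sum_{\substack{\eta\to\eta'\\ \text{filling}}}p(\eta),\\
D=L^{-d}\sum_{\substack{\eta\to\eta'\\ \text{non-filling}}}
\bigl(\sqrt{p(\eta')}-\sqrt{p(\eta)}\bigr)^2,\qquad \E=D+r .
\end{gather*}
By translation invariance, the terms belonging to one ordered pair of sites, summed
without the factor $L^{-d}$, are at most $r$ and $D$ respectively. Let $m$ be the
expected number of vacant cells divided by $L^d$. Along the evolution $m'=-r$ and
\[
h'=L^{-d}\sum_{\eta\to\eta'}p(\eta)\log\frac{p(\eta)}{p(\eta')} .
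\]
The non-filling moves come in opposite pairs and contribute at least $D$. For a
filling move use $a\log(a/b)\ge a\log\epsilon+a-\epsilon b$, with
$\epsilon=(1+t)^{-2}$. This gives
\begin{equation}\label{ent}
h'\ge\E-2r\log(1+t)-C(1+t)^{-2}.
\end{equation}
Since $0\le h\le z\log2$, an integration by parts yields
\begin{equation}\label{budget}
\int_0^T\E\,dt\le C+2\int_0^T\frac{m(t)}{1+t}\,dt .
\end{equation}

Call a state on $\C$ {\it move-invariant} if each move, regarded as a map on the
configurations in which it is allowed, preserves measure. If $A$ is the set where
a given move $\sigma$ is allowed and non-filling, then by Cauchy--Schwarz
\begin{equation}\label{db}
\sum_{\eta\in A}|p(\eta)-p(\sigma\eta)|\le2\sqrt D .
\end{equation}

\begin{theorem}\label{high}
For $\rho_c<\rho<1$ the only ETIS state of density $\rho$ is $\nu_\rho$. Every TIS
state is a mixture of ergodic states on $F$, the states $\nu_\rho$, and the point
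mass on the full configuration.
\end{theorem}

\begin{proof}
Moves on $\C$ are reversible and conserve particles. So $\nu_\rho$ is stationary,
and it is extremal because it is ergodic. By Lemma~\ref{dich} it remains to
consider a TIS state $\mu$ on $\C$.

Restrict a sample of $\mu$ to a cube of side $L$, occupy all sites near the
boundary, and translate the result uniformly around the torus. This gives a TI law
on covers. Its evolution has $m=0$, so $\int_0^TD\le C$, and at each fixed time it
converges locally to $\mu$ as $L\to\infty$. Averaging \eqref{db} over $[0,T]$ and
letting first $L$ and then $T$ tend to infinity shows that $\mu$ is move-invariant.
The ergodic component of a configuration is determined by spatial averages, which a
move does not change. So almost every ergodic component is move-invariant, and we
may assume that $\mu$ is ergodic, with density $\rho_c<\rho<1$.

By Lemma~\ref{chain}, free particles have a density $a>0$. By Lemma~\ref{relay},
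for local $g$ and all distant sites $f$,
\[
\mu\bigl(g(\eta-e);\,e\text{ free},\,f\text{ empty}\bigr)
=\mu\bigl(g(\eta);\,e\text{ empty},\,f\text{ free}\bigr).
\]
Averaging over $f$ gives \eqref{gnz} with $\lambda=a/(1-\rho)$. Hence
$\mu=\nu_\rho$.
\end{proof}

\subsection{Evolution from a Bernoulli measure}

\begin{theorem}\label{conv}
If $\mu_0$ is the Bernoulli measure of density $\rho\in(\rho_c,1)$, then
$\mu_t\to\nu_\rho$ weakly as $t\to\infty$.
\end{theorem}

There are two difficulties. Filling moves can lower the entropy, and a limit state
might be a mixture of Gibbs states of different densities. We deal with both by
working on the length scale $\sqrt t$. In this subsection constants may depend on
$\rho$, but not on the size of the torus.

\begin{lemma}\label{transport}
Let $p$ be a TI law on the torus. Let the sites $e,f$ and the cell $u$ be within
distance $R\ge1$ of each other, with $e$ and $f$ in disjoint cells. Then:

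(a) $p(e\text{ free},\ u\text{ vacant})\le CR^2\E$.

(b) $\sum_\zeta\bigl(\sqrt{p(\zeta+e)}-\sqrt{p(\zeta+f)}\bigr)^2\le CR^2\E$, where
the sum is over those $\zeta$ in which $e$ and $f$ are empty and none of their four
cells is vacant.

(c) The probability that $u$ is vacant and that $e$ starts a chain of at most $k$
particles is at most $C_kR^2\E$.
\end{lemma}

\begin{proof}
Fix a self-avoiding path of length at most $CR$ which begins with the site $e$ and
ends at the cell $u$, or with the site $f$. In case (a) put $\zeta=\eta-e$. Cut the
path at its first cell which is vacant in $\zeta$, if there is one. Call the
remaining sites $e_1,\dots,e_l$; both $e_1$ and $e_l$ are empty in $\zeta$.

Let $J=\{j_0<\dots<j_q\}$ consist of $1$, $l$, and those odd $i$ with $1<i<l$ for
which $\zeta(e_{i-1})=\zeta(e_{i+1})=1$. Emptying all the sites indexed by $J$
creates no vacant cell. Starting from $\zeta+e_1$, exchange occupations according
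to the sequence of transpositions
\[
(j_0j_1),\dots,(j_{q-1}j_q),(j_{q-2}j_{q-1}),\dots,(j_0j_1),
\]
whose product takes $\zeta+e_1$ to $\zeta+e_l$. Each exchange either does nothing
or carries a particle forward along the path, and in the latter case we perform it
by Lemma~\ref{relay}. We stop at a filling move if there is one, which happens
exactly when the last cell is vacant. In all there are at most $2l$ moves.

We claim that a given move from a given configuration arises from at most $C$
choices of $\zeta$. Between consecutive elements of $J$ there are never four
consecutive occupied sites. So during an exchange the configuration differs from
the one before the exchange, with the carried particle removed, only within bounded
distance of the current move. The latter configuration is therefore known up to $C$
choices. It determines $l$, since the vacant set has not changed, and it determines
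$J$, since it agrees with $\zeta$ off $J$. The position of the move identifies the
transposition up to two choices. Undoing the earlier transpositions recovers
$\zeta$, which proves the claim.

Now telescope $\sqrt p$ along the moves, apply Cauchy--Schwarz, and sum over
$\zeta$. Each of the $CR$ pairs of sites on the path contributes at most $C\E$. For
the $\zeta$ with no vacant cell on the path, this gives the bound in (b). For the
others the sequence ends at a configuration admitting a filling move, and we get
$\sum_\zeta p(\zeta+e)\le CR^2\E$. This proves (a) and, applied from both ends of
the path, completes (b).

For (c), first make the at most $k$ moves of Lemma~\ref{chain}. This map is at most
$C_k$-to-one. It either ends with a filling move or produces a free particle near
$e$, to which (a) applies.
\end{proof}

Fix a nonzero Lipschitz function $\phi\ge0$ supported in $[0,1]^d$. For large $R$,
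and $L\ge CR$, let $\phi_R(x)$ be proportional to $\phi(x/R)$, with sum one. Put
\[
Y_R=\frac1z\sum_x\phi_R(x)\,n_x,\qquad
\gamma(t)=\frac1t\int_0^t\sqrt{\E(s)}\,ds .
\]
Hardy's inequality gives $\int_0^T\gamma^2\le4\int_0^T\E$. From now on $p_t$ is the
law on the torus of the process started from the Bernoulli measure, and $E$ denotes
expectation.

\begin{lemma}\label{current}
At time $t$, $\ E(Y_R-\rho)^2\le C/R+Ct^2\gamma(t)^2/R^2$.
\end{lemma}

\begin{proof}
Only $CR^d$ pairs of sites can change $Y_R$, each by at most $CR^{-d-1}$. Let
$\Psi=(Y_R-\rho)^2$. Filling moves contribute at most $Cr/R$ to $(E\Psi)'$. The
others contribute
\[
\frac12\sum_{\eta\to\eta'}\bigl(p(\eta)-p(\eta')\bigr)\bigl(\Psi(\eta')-\Psi(\eta)\bigr)
\le\frac CR\sqrt D\,\bigl(E\Psi+R^{-1}\bigr)^{1/2},
\]
by Cauchy--Schwarz. So $y=E\Psi+R^{-1}+Cm/R$ satisfies
$y'\le CR^{-1}\sqrt{Dy}$, and $y(0)\le C/R$. Integrating $(\sqrt y)'$ gives the
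result.
\end{proof}

Let $m_\infty(t)$ be the analogue of $m(t)$ for the infinite lattice.

\begin{lemma}\label{finite}
There is $C_1$ such that, for each $T$ and all sufficiently large $L$,
$\int_0^T\E\,dt\le C_1$. Moreover $\int_0^\infty m_\infty(t)(1+t)^{-1}dt<\infty$.
\end{lemma}

\begin{proof}
Let $Z_R=\sum_x\phi_R(x)({\bf1}\{n_x=0\}+{\bf1}\{n_{x'}=0\})$, so that $EZ_R=m$. Put
$\delta=(z\rho-1)/2$ and let $A$ be the event that $zY_R\ge1+\delta$.

Give each site the weight $\phi_R$ of its even cell. On $A$ the surplus particles
have total weight at least $\delta$. Chains are disjoint, so those which start
chains of more than $k$ particles have weight at most $z/k+C/R$ when $R\ge k$. Fix
$k\ge4z/\delta$. Then for large $R$, on $A$, the particles starting chains of at
most $k$ particles have weight at least $\delta/2$. Lemma~\ref{transport}(c) gives
\[
E[Z_R;A]\le CR^2\E .
\]

Given $\kappa>0$, use Theorem~\ref{crit}(b) to choose $t_0$ with
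$m_\infty(t_0)<\kappa/4$. At the fixed time $t_0$ covariances are summable,
uniformly in $L$. So for large $L$ the event $Z_R(t_0)>\kappa$ has probability at
most $C_\kappa/R$. Since $Z_R$ decreases in time, Lemma~\ref{current} gives for
$t\ge t_0$
\[
E[Z_R;A^c]\le\kappa P(A^c)+C_\kappa/R\le C\kappa\,t^2\gamma^2/R^2+C_\kappa/R .
\]
Take $R=\theta\sqrt t$ and add the two estimates. For $t$ larger than a constant
depending on $\theta$ and $\kappa$,
\[
m(t)\le C\theta^2t\,\E(t)+C\kappa\theta^{-2}t\,\gamma(t)^2+C_{\kappa,\theta}\,t^{-1/2}.
\]
By Hardy's inequality,
\[
\int_0^T\frac{m(t)}{1+t}\,dt\le C_{\kappa,\theta}
+C(\theta^2+\kappa\theta^{-2})\int_0^T\E\,dt .
\]
Choose $\theta$, and then $\kappa$, so that the last coefficient is at most $1/4$.
With \eqref{budget} this bounds both integrals uniformly in $T$. Letting
$L\to\infty$ gives the second statement.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{conv}]
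Let $\tau_j\to\infty$ be such that $\mu_{\tau_j}\to\mu$. Choose torus sizes
$L_j\ge j\tau_j$, divisible by $j!$, so large that Lemma~\ref{finite} applies with
$T=\tau_j$, that $|m-m_\infty|\le1/\tau_j$ on $[0,\tau_j]$, and that
$p_{\tau_j}\to\mu$ locally. Since $\int_0^{\tau_j}(\E+\gamma^2)\le5C_1$, there are
times $t_j\in[\sqrt{\tau_j},\tau_j]$ with $t_j(\E+\gamma^2)(t_j)\to0$. Put
$R=\sqrt{t_j}$. Under $p_{t_j}$ we then have
\[
R^2\E\to0,\qquad m\to0,\qquad Y_R\to\rho\ \text{ in mean square}.
\]

\smallskip\noindent{\it Step 1: the law at time $t_j$.}
Let $Q$ be the set of sites of positive weight, and let $a_R$ be $z^{-1}$ times the
total weight of the free particles. The corresponding quantity for empty sites is
$1-Y_R$. Let $e$ be within distance $CR$ of $Q$, and let $|g|\le1$. Suppose that
removing a particle at $f$ changes $g$ by $o(1)$, uniformly, for all $f$ outside a
set of weight $o(1)$. Multiply $p(\zeta+e)-p(\zeta+f)$ by $g(\zeta)$, sum as in
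Lemma~\ref{transport}(b), and average over $f$ with the weights. The requirement
that the four cells be non-vacant can be dropped at a cost $Cm$. We obtain
\begin{equation}\label{approx}
(1-\rho)E\bigl[g(\eta-e);\,e\text{ free}\bigr]
-E\bigl[g(\eta)\,a_R;\,e\text{ empty}\bigr]\longrightarrow0,
\end{equation}
uniformly in such $e$ and $g$.

Choose $x$ with law $\phi_R$, independently of $\eta$. Let $(\xi,a)$ be any limit in
law of the pair formed by $\eta$ seen from $x$ and $a_R$. Given $a$, the law of
$\xi$ is TI and carried by $\C$. It has density $\rho$, since $Y_R\to\rho$. It is
move-invariant by \eqref{db}, since a move changes $a_R$ by $O(R^{-d})$. Take $g$ in
\eqref{approx} to be a local function near $x$ times a Lipschitz function of $a_R$.
We find that this conditional law satisfies \eqref{gnz} with
$\lambda=a/(1-\rho)$. By Lemma~\ref{chain} it has free particles, so $\lambda>0$,
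and by Lemma~\ref{gibbs}, $\lambda=\lambda_\rho$. Hence
$a_R\to(1-\rho)\lambda_\rho$ in probability, and $p_{t_j}\to\nu_\rho$ locally.

\smallskip\noindent{\it Step 2: the entropy at time $t_j$.}
Let $B$ consist of the sites in the even cells of a cube of fixed side $\ell$, placed
near the origin with negative first coordinates. Let $\omega$ be the configuration
outside $B\cup Q$. For $e\in B$ we may take $g$ in \eqref{approx} to be any function
of $(\eta_B,\omega)$ bounded by one. Thus the joint law $q$ of $(\eta_B,\omega)$
satisfies
\[
\sum|q(\beta+e,\omega)-\lambda_\rho\,q(\beta,\omega)|\to0,
\]
where the sum is over the pairs in which $e$ is empty and no cell meeting $B$ is
vacant. Pairs with such a vacant cell have probability $O(m)$. So the conditional
law of $\eta_B$ given $\omega$ approaches the Gibbs conditional law in mean total
variation. Writing $H$ for Shannon entropy, and using Step~1 and the Markov property
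of $\nu_\rho$,
\[
H(\eta_B\mid\omega)\to H_{\nu_\rho}(\eta_B\mid\eta_{B^c})
\ge\ell^ds(\nu_\rho)-C\ell^{d-1}.
\]
Tile the torus by translates of $B$, ordered lexicographically. For all but a
fraction $O(R/L_j)$ of them, the corresponding translate of $Q$ lies in later tiles.
The chain rule therefore gives $\liminf h(t_j)\ge s(\nu_\rho)-C/\ell$, and $\ell$ is
arbitrary.

\smallskip\noindent{\it Step 3: passage to time $\tau_j$.}
The function $m_\infty$ is decreasing, so Lemma~\ref{finite} implies
$m_\infty(t)\log t\to0$. Hence
\[
\int_{t_j}^{\tau_j}r\log(1+t)\,dt
\le m(t_j)\log(1+t_j)+\int_{t_j}^{\tau_j}\frac{m(t)}{1+t}\,dt\longrightarrow0 .
\]
By \eqref{ent}, $\liminf h(\tau_j)\ge s(\nu_\rho)$, and subadditivity of entropy
gives $s(\mu)\ge s(\nu_\rho)$. The state $\mu$ is TI, is carried by $\C$, and has
density $\rho$. By Lemma~\ref{gibbs}, $\mu=\nu_\rho$.
\end{proof}

\section{Summary}

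On these lattices the FEP has a single threshold, $\rho_c=1/z$. The ETIS states are
the ergodic frozen states, with densities up to $\rho_c$, and one curve of Gibbs
states running from the full configuration down to the dimer states of maximal
entropy. The activity exponent is $\beta=1$ in every dimension, whereas simulations
on $\Z^2$ give $\beta\approx0.62$ \cite{GLS2,ERSS}. The lattice thus appears to
affect the universality class. Consistently with this, Theorem~\ref{poly} below
shows that on a torus the irreversible part of the evolution never takes more than
polynomial mean time, while exponentially long transients are observed on the
square lattice \cite{ERSS}.

Two natural questions remain open. We have not shown that the process started from
the Bernoulli measure of density $\rho_c$ selects the dimer state of maximal
entropy. Nor have we described the frozen limit states for $\rho<\rho_c$.

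\appendix

\section{Estimates for the Gibbs states}\label{rec}

A {\it system} is a finite set of sites with fugacities $\lambda_e>0$, together with
a set of {\it constrained} cells, each containing a site of the system. Its measure
gives weight $\prod_e\lambda_e^{\eta(e)}$ to each configuration in which no
constrained cell is vacant. Finite-volume Gibbs measures are of this form.
Conditioning on the value at a site gives another system.

\begin{lemma}\label{est}
Consider systems with all fugacities equal to $\lambda$.

(a) If two systems agree within distance $k$ of a cell $v$, their laws on the sites
of $v$ differ by at most $C_\lambda(1+\lambda)^{-k}$.

(b) If $A$ is a set of even cells and $g\ge0$ depends only on the sites of one cell,
then $|{\rm Cov}(g,N_A)|\le2z\,Eg$.
\end{lemma}

\begin{proof}
Say that $e=vw$ {\it points to} $w$ if $v$ is unconstrained, and let $y$ be the
probability that $e$ is occupied. If $w$ is also unconstrained, then
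$y=\lambda_e/(\lambda_e+1)$. Otherwise let $e_1,e_2,\dots$ be the other sites of $w$
in the system. Let $y_i$ be the probability that $e_i$ is occupied after we delete
$e,e_1,\dots,e_{i-1}$, release the constraint at $w$, and release any constraint
which can no longer be met. In this smaller system $e_i$ points away from $w$, and
\begin{equation}\label{recursion}
y=\frac{\lambda_e}{\lambda_e+P},\qquad P=1-\prod_i(1-y_i).
\end{equation}
(A constraint at another cell is released only after some $y_i=1$, and then the
product vanishes anyway.)

To find the law on the sites of $v$, first release the constraint at $v$. The
probability of each pattern is then a product of at most $z$ factors of the form $y$
or $1-y$, for sites pointing away from $v$. If $v$ was constrained, we then condition
on its being non-vacant, an event of probability at least $\lambda/(1+\lambda)$.

(a) From \eqref{recursion},
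\[
\sum_i\Bigl|\frac{\partial\log y}{\partial\log y_i}\Bigr|
=\frac{\sum_iy_i\prod_{j\ne i}(1-y_j)}{\lambda+P}\le\frac P{\lambda+P}\le\frac1{1+\lambda}.
\]
Since all these probabilities lie in $[\lambda/(1+\lambda),1]$, iteration proves (a).

(b) Let $\chi(e)$ be the indicator that the even cell of $e$ is in $A$, and put
$\lambda_e=\lambda\exp(\theta\chi(e))$. For $y<1$ let $\omega$ be the
$\theta$-derivative of $\log(y/(1-y))$. By \eqref{recursion},
\[
\omega=\chi(e)-\sum_{i:\,y_i<1}c_i\omega_i,\qquad
c_i=\frac{y_i\prod_j(1-y_j)}P\ge0,\qquad\sum_ic_i\le1 .
\]
We claim that $\omega\in[0,1]$ if $e$ points to an even cell, and
$\omega\in[\chi(e)-1,\chi(e)]$ if it points to an odd cell. If $w$ is unconstrained,
then $\omega=\chi(e)$ and both hold. Otherwise the claim follows by induction on the
size of the system, because $\chi(e_i)=\chi(e)$ when $w$ is even.

Thus each factor $y$ or $1-y$ either vanishes identically or has logarithmic
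derivative at most one in absolute value. For the probability of a pattern, after
the conditioning, the bound is $2z$. Since ${\rm Cov}(g,N_A)$ is the
$\theta$-derivative of $Eg$ at $\theta=0$, (b) follows.
\end{proof}

\section{The transient on a torus}\label{torus}

\begin{theorem}\label{poly}
For all large $L$ and every initial configuration on the torus of side $L$, the mean
time to reach $F\cup\C$ is at most $CL^{8d}$.
\end{theorem}

\begin{proof}
Put $n=L^d$. For $u$ even and $w$ odd, let $N(u,w)$ be the number of dimer coverings
of the torus with the cells $u$ and $w$ removed. We first recall the argument of
\cite{KRS} showing that $N(u,w)\le2|\D|$.

Let $N(u,w)=N_*$ be maximal, and let $w'$ be adjacent to $u$. By symmetry
$N(u',w')=N_*$ for some $u'$. If $w'=w$ or $u'=u$, then adding a dimer gives
$N_*\le|\D|$. Otherwise superpose two matchings which miss $\{u,w\}$ and
$\{u',w'\}$. The alternating path from $u$ ends at $w$ or at $u'$. Exchange the
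matchings along it, and add the dimer $uw'$ to the one which then misses these two
cells. We get a dimer covering and a matching missing $\{u',w\}$, and the map is at
most two-to-one. So $N_*^2\le2|\D|N_*$.

Now let $\Omega$ be the set of configurations which have a given nonempty vacant set
and at least one crowded cell. The process killed at its first filling move is
symmetric on $\Omega$, with Dirichlet form
\[
\mathcal Q(g)=\frac12\sum_{\text{non-filling}}\bigl(g(\eta')-g(\eta)\bigr)^2
+\sum_{\text{filling}}g(\eta)^2 .
\]
For $\eta\in\Omega$ and $M\in\D$, choose a surplus particle $e_0=v_0w_0$, exchanging
the parities if necessary. Make the moves of its chain relative to $M$. If they
produce a free particle, continue by Lemma~\ref{relay} along a shortest path to the
nearest vacant cell. This gives a sequence of at most $Cn$ moves which ends with a
filling move.

We count the pairs $(\eta,M)$ whose sequence passes through a given configuration.
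Suppose that $i\ge1$ moves of the chain have been made. Remove from $M$ the dimers
$w_jv_{j+1}$ for $0\le j<i$, and add $v_jw_j$ for $1\le j<i$. The result is a
matching $M'$ which misses exactly $w_0$ and $v_i$. From $e_0$, $M'$ and the current
configuration we recover the chain: the only particle of $w_j$ points to $v_{j+1}$,
and $M'$ then gives $w_{j+1}$. So there are at most $Cn^2|\D|$ pairs at the chain
stage, including the case $i=0$. During the second stage, the configuration at the
end of the chain is determined by the current move and three further sites. Hence
each move is used by at most $Cn^5|\D|$ pairs.

Telescoping $g$ along these sequences, and applying Cauchy--Schwarz, gives
$\sum_\Omega g^2\le Cn^6\mathcal Q(g)$. The probability of no filling move before
time $t$ is therefore at most $|\Omega|^{1/2}\exp(-ct/n^6)$, and the mean waiting
time is at most $Cn^7$. There are at most $2n$ filling moves in all.
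\end{proof}

\begin{thebibliography}{99}

\bibitem{AGLS} A. Ayyer, S. Goldstein, J. L. Lebowitz, and E. R. Speer, Stationary
States of the One-Dimensional Facilitated Asymmetric Exclusion Process.
arXiv:2010.07257.

\bibitem{BESS} O. Blondel, C. Erignoux, M. Sasada, and M. Simon, Hydrodynamic Limit
for a Facilitated Exclusion Process. {\it Ann. Inst. H. Poincar\'e Probab. Statist.}
{\bf56}, 667--714 (2020).

\bibitem{BP} R. Burton and R. Pemantle, Local Characteristics, Entropy and Limit
Theorems for Spanning Trees and Domino Tilings via Transfer-Impedances. {\it Ann.
Probab.} {\bf21}, 1329--1371 (1993).

\bibitem{ERSS} C. Erignoux, A. Roget, A. Shapira, and M. Simon, Hydrodynamic Behavior
near Dynamical Criticality of a Facilitated Conservative Lattice Gas.
arXiv:2403.09324.

\bibitem{G} H.-O. Georgii, {\it Canonical Gibbs Measures}. Lecture Notes in
Mathematics {\bf760}, Springer, 1979.

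\bibitem{GLS1} S. Goldstein, J. L. Lebowitz, and E. R. Speer, Stationary States of
the One-Dimensional Discrete-Time Facilitated Symmetric Exclusion Process.
arXiv:2201.05175.

\bibitem{GLS2} S. Goldstein, J. L. Lebowitz, and E. R. Speer, Approach to
Hyperuniformity of Steady States of Facilitated Exchange Processes.
arXiv:2401.16505.

\bibitem{GBM} C. Guha Ray, A. Banerjee, and P. K. Mohanty, Towards a Matrix Product
Ansatz in Two Dimensions. arXiv:2605.20160.

\bibitem{GPV} M. Z. Guo, G. C. Papanicolaou, and S. R. S. Varadhan, Nonlinear
Diffusion Limit for a System with Nearest Neighbor Interactions. {\it Commun. Math.
Phys.} {\bf118}, 31--59 (1988).

\bibitem{HL} D. Hexner and D. Levine, Hyperuniformity of Critical Absorbing States.
{\it Phys. Rev. Lett.} {\bf114}, 110602 (2015).

\bibitem{H} R. Holley, Free Energy in a Markovian Model of a Lattice Spin System.
{\it Commun. Math. Phys.} {\bf23}, 87--99 (1971).

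\bibitem{JS} M. Jerrum and A. Sinclair, Approximating the Permanent. {\it SIAM J.
Comput.} {\bf18}, 1149--1178 (1989).

\bibitem{KRS} C. Kenyon, D. Randall, and A. Sinclair, Approximating the Number of
Monomer-Dimer Coverings of a Lattice. {\it J. Stat. Phys.} {\bf83}, 637--659 (1996).

\bibitem{K} R. Kenyon, Local Statistics of Lattice Dimers. {\it Ann. Inst. H.
Poincar\'e Probab. Statist.} {\bf33}, 591--618 (1997).

\bibitem{KOS} R. Kenyon, A. Okounkov, and S. Sheffield, Dimers and Amoebae. {\it Ann.
of Math.} {\bf163}, 1019--1056 (2006).

\bibitem{KLS} S. Kim, S. Lee, and I. Seo, Facilitated Exclusion Process in Higher
Dimensions: Recurrent Structure and Transient Dynamics. arXiv:2609.18885.

\bibitem{LLL} C. Lin, J. Liu, and P. Lu, A Simple FPTAS for Counting Edge Covers.
{\it Proc. SODA} (2014).

\bibitem{LLZ} J. Liu, P. Lu, and C. Zhang, FPTAS for Counting Weighted Edge Covers.
{\it Proc. ESA} (2014).

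\bibitem{LN} R. Lyons and F. Nazarov, Perfect Matchings as IID Factors on
Non-Amenable Groups. {\it European J. Combin.} {\bf32}, 1115--1125 (2011).

\bibitem{RPV} M. Rossi, R. Pastor-Satorras, and A. Vespignani, Universality Class of
Absorbing Phase Transitions with a Conserved Field. {\it Phys. Rev. Lett.} {\bf85},
1803 (2000).

\bibitem{R} D. Ruelle, {\it Thermodynamic Formalism}, Second Edition. Cambridge
University Press, 2004.

\bibitem{S} A. Schrijver, Counting 1-Factors in Regular Bipartite Graphs. {\it J.
Combin. Theory Ser. B} {\bf72}, 122--135 (1998).

\bibitem{Sh} S. Sheffield, Random Surfaces. {\it Ast\'erisque} {\bf304} (2005).

\end{thebibliography}
\end{document}
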